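\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Vss}{V^{\mathrm{ss}}}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[Permutation bases for $K$-theory]{Permutation bases for the $K$-theory of GIT quotients and spherical varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

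\begin{abstract}
Gui, Qin, Shen and Xiong showed that the total cohomology of a smooth projective toric variety is a permutation representation of the symmetry group of its fan. Such a variety is a GIT quotient of a vector space by a torus. We replace the torus by any connected reductive group, allow the quotient to be a non-compact orbifold, and work over $\Z$: the Grothendieck group has a basis permuted by any finite group of symmetries of the GIT data. We prove the same for every finite group of automorphisms of a smooth projective spherical variety. The proof uses Morse theory on a Landau--Ginzburg model.
\end{abstract}

\maketitle

\section{Introduction}

A finite group $G$ of symmetries of a complete simplicial fan $\Sigma$ acts on the cohomology of the toric variety $X_\Sigma$. For the fan of Weyl chambers, Stembridge~\cite{Stembridge} found that $H^*(X_\Sigma)$, with its grading forgotten, is a permutation representation. Stanley asked whether this is so for all proper actions \cite[Question 11.1]{Stembridge}. Gui, Qin, Shen and Xiong \cite[Theorem 1.2]{GQSX} proved it for every smooth projective $X_\Sigma$, whether or not the action is proper.

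There is an integral form of this property. A \emph{permutation lattice} is a $G$-module isomorphic to $\Z[S]$ for a finite $G$-set $S$. Working with Galois actions, Merkurjev and Panin~\cite{MP} showed that $K_0$ of a smooth projective toric variety is a direct summand of a permutation lattice, and asked whether it is one; see~\cite{EHLZ} for a categorical version of their theorem. Xie~\cite{Xie} answered this for surfaces, and Wuebben~\cite{Wuebben} recently did so for toric Fano varieties. Permutation bases are also known for some non-toric quotients. For example, Castravet and Tevelev~\cite{CT} obtain one for the symmetric quotient $(\PP^1)^p/\!/\mathrm{PGL}_2$, $p$ odd, from an invariant exceptional collection. This suggests the following question.

\begin{question}\label{ques}
A smooth projective toric variety is a GIT quotient of a vector space by a torus, and it is spherical under a torus. Does the permutation property hold when, in either description, the torus is replaced by a connected reductive group?
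\end{question}

We show that the answer is affirmative in both cases, and over $\Z$. The ground field is $\C$. Consider an extension of algebraic groups
\[
1\longrightarrow H\longrightarrow \widehat H\longrightarrow G\longrightarrow 1
\]
with $H$ connected reductive and $G$ finite. Let $V$ be a finite-dimensional representation of $\widehat H$, and let $\theta$ be a character of $H$ invariant under conjugation by $\widehat H$. Let $\Vss$ be the $\theta$-semistable locus for $H$. Then $G$ acts on the Grothendieck group $K_0^H(\Vss)$ of the stack $[\Vss/H]$.

\begin{theorem}\label{thm:main}
Suppose that every point of $\Vss$ has finite stabilizer in $H$. Then there is a finite $G$-set $S$ with
\[
K_0^H(\Vss)\cong \Z[S]
\]
as $G$-modules. If $H$ acts freely on $\Vss$, then the smooth variety $X=V/\!/_\theta H$ satisfies $K_0(X)\cong\Z[S]$ and, after forgetting the grading, $H^*(X;\Q)\cong\Q[S]$.
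\end{theorem}

To recover \cite[Theorem 1.2]{GQSX}, use the Cox construction \cite[Chapter 14]{CLS}: take $V=\C^{\Sigma(1)}$, $H=\operatorname{Hom}(\operatorname{Pic}X_\Sigma,\C^\times)$, $\widehat H=H\rtimes G$, and let $\theta$ be an invariant ample class.

Theorem~\ref{thm:main} has no Fano or compactness hypothesis, and it assumes nothing about the quotient by a maximal torus of $H$. For instance, it applies to the moduli space of representations of any finite quiver whenever semistability and stability coincide~\cite{King}. Here $G$ is the group of automorphisms of the quiver that preserve the dimension vector and the stability parameter.

\begin{theorem}\label{thm:spherical}
Let $X$ be a smooth projective spherical variety, and let $G$ be any finite group of automorphisms of $X$. Then $K_0(X)\cong\Z[S]$ and $H^*(X;\Q)\cong\Q[S]$ for a finite $G$-set $S$.
\end{theorem}

The idea of obtaining $S$ from the critical points of an invariant Morse perturbation of a mirror potential is taken from~\cite{GQSX} and rests on work of Roberts~\cite{Roberts}. To retain integral information we use Lefschetz thimbles instead of Jacobian algebras. That thimbles should compute $K$-theory is familiar from toric mirror symmetry, notably from Iritani's work~\cite{Iritani}, and it is the principle behind~\cite{Wuebben}. We need no mirror theorem, because the relevant relative cohomology group can be computed directly.

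For nonabelian $H$ we pass to a maximal torus and take the part on which the Weyl group acts by the sign character, following Ellingsrud--Str\o mme~\cite{ES} and Harada--Landweber~\cite{HaLa}. Two difficulties arise.
\begin{itemize}
\item The maximal torus may have strictly semistable points, so that its quotient has a $K$-group of infinite rank. We remove them by a polyhedral form of Kirwan's partial desingularization~\cite{Kirwan85}, and show that the sign part does not change.
\item The sign part of a permutation lattice has a basis that is only permuted up to sign. We remove the signs by combining Halpern-Leistner's window theorem~\cite{HL} with a computation in group cohomology.
\end{itemize}

Section~\ref{sec:2} collects facts on GIT quotients, permutation lattices and invariant Morse functions. Theorem~\ref{thm:main} is proved in Section~\ref{sec:3}, and Theorem~\ref{thm:spherical} is deduced from it in Section~\ref{sec:4}. Section~\ref{sec:5} interprets the characters and discusses the limits of the results.

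\section{Preliminaries}\label{sec:2}

\subsection{GIT quotients}
In this subsection we do not assume that stabilizers are finite. Fix a maximal torus and a Borel subgroup $T\subseteq B\subseteq H$. Let $\Lambda$ be the character lattice of $T$, $W$ the Weyl group, and $\rho$ the half-sum of the positive roots. All pairs $(B,T)$ are conjugate under $H$, so
\[
\Gamma:=N_{\widehat H}(T)/T=W\rtimes G,
\]
where $G$ is identified with the stabilizer of $B$. Thus $G$ fixes $\rho$, while $\Gamma$ fixes $\theta$ and preserves the coset $\rho+\Lambda$.

Let $\beta_1,\dots,\beta_n\in\Lambda$ be the weights of $V$, listed with multiplicity. Indexing them by the pairs $(\beta,j)$ with $1\le j\le\dim V_\beta$, we get an action of $\Gamma$ on $[n]=\{1,\dots,n\}$ with $\beta_{\gamma i}=\gamma\beta_i$. For a cocharacter $\lambda$ of $T$, let $V^{\lambda\ge0}$ be the sum of the weight spaces with $\langle\beta,\lambda\rangle\ge0$. It is stable under the parabolic subgroup $P(\lambda)$.

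A point is semistable if some semi-invariant of weight $k\theta$, $k>0$, does not vanish at it. In particular $V^{\lambda\ge0}$ is unstable when $\langle\theta,\lambda\rangle<0$. We use the following results of Kempf, Hesselink and Kirwan, in the form given in \cite[Section 2]{Hoskins} and \cite[Section 2.1]{HL}.
\begin{enumerate}
\item[(K1)] An unstable point fixed by a subtorus $T'\subseteq T$ is unstable for the centralizer of $T'$. Indeed, its optimal parabolic subgroup contains its stabilizer, and every maximal torus of that parabolic subgroup contains an optimal cocharacter.
\item[(K2)] A $W$-invariant integral inner product on cocharacters determines a stratification of the unstable locus. There are $H$-stable open sets $\Vss=U_0\subset U_1\subset\dots\subset U_m=V$ and primitive cocharacters $\lambda_j$ with $\langle\theta,\lambda_j\rangle<0$ such that
\[
\mathcal S_j:=U_j\setminus U_{j-1}\cong H\times_{P(\lambda_j)}\bigl(V^{\lambda_j\ge0}\cap U_j\bigr).
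\]
The set $V^{\lambda_j\ge0}\cap U_j$ is a vector bundle over its $\lambda_j$-fixed locus $Z_j$. Moreover $Z_j$ is the semistable locus in $V^{\lambda_j}$ for a character of the centralizer $L_j$ of $\lambda_j$.
\end{enumerate}

We write $R(H)=K_0^H(V)$ for the representation ring.

\begin{lemma}\label{lem:summand}
The restriction $R(H)\to K_0^H(\Vss)$ is a split surjection of $G$-modules. In particular $K_0^H(\Vss)$ is torsion-free.
\end{lemma}
\begin{proof}
Let $w_j$ be the $\lambda_j$-weight along $Z_j$ of the determinant of the conormal bundle of $\mathcal S_j$. Let $\mathbf G\subseteq D^b([V/H])$ consist of the complexes whose derived restriction to each $Z_j$ has $\lambda_j$-weights in $[0,w_j)$. By \cite[Theorem 1.1]{HL}, restriction is an equivalence $\mathbf G\to D^b([\Vss/H])$.

Choose the inner product in (K2) to be $\Gamma$-invariant. Then $\widehat H$ permutes the $H$-conjugacy classes of the pairs $(\lambda_j,Z_j)$, so it preserves $\mathbf G$. Hence $K_0(\mathbf G)\to R(H)\to K_0^H(\Vss)$ are maps of $G$-modules whose composite is bijective.
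\end{proof}

The next lemma is well known; compare~\cite{ES}.

\begin{lemma}\label{lem:chern}
If $H$ acts freely on $\Vss$ with quotient $X$, then the Chern character $K_0(X)\otimes\Q\to H^*(X;\Q)$ is bijective.
\end{lemma}
\begin{proof}
We use rational coefficients. It suffices to show that the cycle map $CH_H^*(U_j)\to H_H^*(U_j)$ is bijective for $j=0$. It is bijective for $U_m=V$.

By the Atiyah--Bott criterion the stratification is equivariantly perfect~\cite{Kirwan84}, so the Gysin sequences
\[
0\to H_H^*(\mathcal S_j)\to H_H^*(U_j)\to H_H^*(U_{j-1})\to0
\]
are exact. The same fact for $L_j$ shows that $H_H^*(\mathcal S_j)=H^*_{L_j}(Z_j)$ is a quotient of $H^*_{L_j}(\mathrm{pt})$, hence is spanned by algebraic classes. Comparing with the right exact localization sequence of Chow groups, we see that bijectivity passes from $U_j$ to $U_{j-1}$.
\end{proof}

\subsection{Permutation lattices}
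Call a lattice \emph{monomial} if it has a finite basis which the group permutes up to sign.

\begin{lemma}\label{lem:perm}
Let $G$ be a finite group.
\begin{enumerate}
\item Permutation lattices are closed under induction, duals and extensions.
\item If a monomial lattice is a direct summand of $\Z[S']$ for a possibly infinite $G$-set $S'$, then it is a permutation lattice.
\end{enumerate}
\end{lemma}
\begin{proof}
Shapiro's lemma gives $H^1(G,\Z[S'])=0$ for every $G$-set $S'$. For finite $S_1,S_2$ we obtain $\operatorname{Ext}^1_G(\Z[S_1],\Z[S_2])=H^1(G,\Z[S_1\times S_2])=0$, so extensions split. The rest of (1) is clear.

A monomial lattice has the form $\bigoplus_j\operatorname{Ind}_{G_j}^G\Z_{\sigma_j}$ with characters $\sigma_j\colon G_j\to\{\pm1\}$. Its first cohomology is $\bigoplus_jH^1(G_j,\Z_{\sigma_j})$, and the $j$-th term is $\Z/2$ if $\sigma_j\ne1$. In the situation of (2) this cohomology vanishes, so all $\sigma_j$ are trivial.
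\end{proof}

For a module $L$ over $\Gamma=W\rtimes G$, define the $G$-module
\[
\Alt(L)=\bigl(L/\langle wl-\sgn(w)l: w\in W,\ l\in L\rangle\bigr)\big/\text{torsion}.
\]
We say that $L$ is \emph{$W$-negligible} if $L\otimes\Q$ does not contain the sign representation of $W$. Equivalently, $\sum_{w\in W}\sgn(w)w$ annihilates $L\otimes\Q$. This property passes to quotients and extensions.

\begin{lemma}\label{lem:alt}
If $L$ is a permutation lattice for $\Gamma$, then $\Alt(L)$ is a monomial lattice for $G$. A surjection of $\Gamma$-modules with $W$-negligible kernel induces an isomorphism on $\Alt$.
\end{lemma}
\begin{proof}
A $W$-orbit in a permutation basis contributes a summand $\Z$ to $\Alt(L)$ if its stabilizers lie in $\ker(\sgn)$, and contributes $0$ otherwise. The group $G$ permutes these summands. In the second statement, the induced map is a surjection of torsion-free groups which is rationally bijective.
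\end{proof}

\subsection{Invariant Morse perturbations}
The following is a global form of Roberts's approximation theorem~\cite{Roberts}. The argument appears for Laurent polynomials in \cite[Lemma 2.1]{Wuebben}.

\begin{lemma}\label{lem:morse}
Let a finite group $\Gamma$ permute the coordinates of $\C^n$ and preserve a smooth locally closed subvariety $Z$. Suppose that each $T_xZ$ is the complexification of a real representation of the stabilizer $\Gamma_x$. Let $\omega$ be a closed invariant algebraic $1$-form on $Z$, and let $\mathcal P$ be the space of invariant polynomials of degree at most $3|\Gamma|$. Then for all $f$ in a dense subset of $\mathcal P$, the zeros of $\omega+df$ on $Z$ are nondegenerate, and hence finite in number.
\end{lemma}
\begin{proof}
Fix $x\in Z$. Multiply a quadratic polynomial by cubes of affine functions, one vanishing at each other point of $\Gamma x$ and none vanishing at $x$. This realizes any $2$-jet at $x$, with zero $2$-jets on the rest of the orbit. By averaging, $\mathcal P$ realizes every $\Gamma_x$-invariant $2$-jet at $x$. A local primitive of $\omega$ near $x$ is $\Gamma_x$-invariant.

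Vanishing of $\omega+df$ at $x$ therefore imposes $e=\dim(T_xZ)^{\Gamma_x}$ independent conditions on $f$. Degeneracy imposes a further condition, since $T_xZ$ carries a nondegenerate invariant quadratic form. The locus of points with stabilizer $\Gamma_x$ has dimension $e$ at $x$. So the variety of pairs $(x,f)$ with $x$ a degenerate zero has dimension less than $\dim\mathcal P$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:3}

\subsection{The abelian model}\label{sec:abelian}
We shall have to enlarge the maximal torus, so in this subsection we work with arbitrary data of the following kind:
\begin{itemize}
\item a finite group $\Gamma$ acting on a lattice $\Lambda$ and on $[n]$, where $n\ge1$;
\item vectors $\beta_1,\dots,\beta_n\in\Lambda$ spanning $\Lambda_\R$, with $\beta_{\gamma i}=\gamma\beta_i$;
\item an invariant vector $\theta\in\Lambda_\R$, not necessarily rational;
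\item a $\Gamma$-stable coset $C$ of $\Lambda$ in $\Lambda_\R$.
\end{itemize}
Define $\beta\colon\R^n\to\Lambda_\R$ by $\beta(y)=\sum y_i\beta_i$. For $I\subseteq[n]$ put
\[
\Pi=\{y\in\R^n_{\ge0}:\beta(y)=\theta\},\qquad
\Pi_I=\{y\in\Pi: y_i=0\text{ for all }i\in I\}.
\]
The group $\Z[C]$, with basis $(e^\mu)_{\mu\in C}$, is a module over $\Z[\Lambda]$. Define the $\Gamma$-module
\[
K(\beta,\theta,C)=\Z[C]\Big/\sum_{\Pi_I=\emptyset}\kappa_I\,\Z[C],
\qquad \kappa_I=\prod_{i\in I}(1-e^{\beta_i}).
\]
We call $\theta$ \emph{generic} if, for every $y\in\Pi$, the vectors $\beta_i$ with $y_i>0$ span $\Lambda_\R$.

\begin{prop}\label{prop:abelian}
If $\theta$ is generic, then $K(\beta,\theta,C)$ is a permutation lattice for $\Gamma$.
\end{prop}

We may assume $\Pi\ne\emptyset$. Let $M=\ker\beta\subseteq\R^n$ and $d=\dim M$. Let $\mathrm{or}$ denote $\Z$ with $\Gamma$ acting by its determinant on $M$. Genericity implies that
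\begin{equation}\label{eq:onto}
\text{the projection $M\to\R^I$ is surjective whenever $\Pi_I\neq\emptyset$.}
\end{equation}
Choose $c\ge1$ such that each of the resulting surjections $M_\C\to\C^I$ has a linear right inverse of norm at most $c$ for the sup norms. Put $\delta=1/(4nc)$.

If $\Pi_I=\emptyset$, then $\sum_{i\in I}y_i$ has a positive minimum on the polyhedron $\Pi$. Multiplying $\theta$ by a large positive number changes neither $K(\beta,\theta,C)$ nor $c$. So we may assume that
\begin{equation}\label{eq:large}
\text{for every $y\in\Pi$, the set $I=\{i:e^{-y_i}\ge\delta\}$ satisfies $\Pi_I\ne\emptyset$.}
\end{equation}

Let $A=\beta^{-1}(C)/\Z^n\subseteq(\R/\Z)^n$. This is a finite disjoint union of translates of a compact $d$-dimensional torus. Write points of $(\C^\times)^n$ as $x_i=\exp(-y_i+2\pi\sqrt{-1}\,a_i)$, and set
\begin{align*}
Z&=\{x:\beta(y)=\theta,\ a\in A\},\\
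\Omega&=\{x\in Z:|x_i|\le1\text{ for all }i\}=\Pi\times A,\\
E&=\{x\in\Omega:|x_i|=1\text{ and }\operatorname{Re}x_i\le0\text{ for some }i\}.
\end{align*}
These sets are $\Gamma$-stable, and $E$ is closed. The variety $Z$ is a finite disjoint union of translates of the algebraic torus $\exp(M_\C)$. Its tangent vectors at $x$ are the vectors $(m_ix_i)_i$ with $m\in M_\C$, so $T_xZ\cong M_\C$ as a representation of $\Gamma_x$.

We compute $H^d(\Omega,E;\Z)$ in two ways.

\begin{lemma}\label{lem:cohomology}
There is a $\Gamma$-isomorphism $H^d(\Omega,E;\Z)\cong K(\beta,\theta,C)\otimes\mathrm{or}$.
\end{lemma}
\begin{proof}
Let $\mathcal L_i$ be the local system on $A$ whose stalk at $a$ is the free abelian group on the lifts of $a_i$ to $\R$. Let $u_i$ be its automorphism which adds $1$ to each lift. We use the same notation for the pullback to $\Omega$.

Let $\mathcal M_i$ be the quotient of $\mathcal L_i$ on $\Omega$ by the extension by zero of $(1-u_i)\mathcal L_i|_{\{y_i>0\}}$. Thus $\mathcal M_i$ restricts to $\Z$ on $\{y_i>0\}$ and to $\mathcal L_i$ on $\{y_i=0\}$. The sheaves $\mathcal L=\bigotimes_i\mathcal L_i$ and $\mathcal M=\bigotimes_i\mathcal M_i$ are $\Gamma$-equivariant.

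On $\Omega\setminus E$ the sheaf $\mathcal M_i$ has a distinguished section. It equals $1$ where $y_i>0$, and it is given by the lift of $a_i$ to $(-\frac14,\frac14)$ where such a lift exists. The product of these sections defines an equivariant map
\[
s\colon j_!\Z\to\mathcal M,\qquad j\colon\Omega\setminus E\hookrightarrow\Omega.
\]

We claim that $s$ is an isomorphism on cohomology. By proper base change for $\Omega\to\Pi$, it suffices to check this on a fiber $\{y\}\times A$. Let $I=\{i:y_i=0\}$, and consider the covering space $A_I=A\times_{(\R/\Z)^I}\R^I$ of $A$. On this fiber, $s$ induces the extension by zero
\[
H_c^*(A_I^\circ)\to H_c^*(A_I),
\]
where $A_I^\circ$ is the preimage of the cube $(-\frac14,\frac14)^I$. By \eqref{eq:onto}, the map $A_I\to\R^I$ is a proper submersion, hence a trivial fiber bundle. The claim follows, and so $H^*(\Omega,E;\Z)=H^*(\Omega;\mathcal M)$.

Now let $p\colon\Omega\to A$ be the other projection. Over a small ball $O\subseteq A$, trivialize $\mathcal L_i$ as $\Z[u_i^{\pm1}]=\Z\oplus\mathfrak a_i$, where $\mathfrak a_i$ is the ideal $(1-u_i)$. On $\Pi\times O$, the sheaf $\mathcal M$ is then the direct sum, over all $I\subseteq[n]$, of the constant sheaves on the closed sets $\Pi_I\times O$ with stalks $\mathfrak a_I=\bigotimes_{i\in I}\mathfrak a_i$.

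Each $\Pi_I$ is convex or empty. Hence $R^kp_*\mathcal M=0$ for $k>0$, and $\mathcal L\to p_*\mathcal M$ is locally the projection $\bigoplus_I\mathfrak a_I\to\bigoplus_{\Pi_I\ne\emptyset}\mathfrak a_I$. In other words,
\[
p_*\mathcal M=\mathcal L\Big/\sum_{\Pi_I=\emptyset}\ \prod_{i\in I}(1-u_i)\,\mathcal L .
\]
The functor $H^d(A;-)$ is right exact on local systems. The covering space $\beta^{-1}(C)$ of $A$ is a disjoint union of translates of $M$ indexed by $C$, so
\[
H^d(A;\mathcal L)=H^d_c(\beta^{-1}(C);\Z)=\Z[C]\otimes\mathrm{or}.
\]
Here $u_i$ acts as multiplication by $e^{\beta_i}$, and the lemma follows.
\end{proof}

For the second computation we use the multivalued potential
\[
\Phi=\sum_ix_i-\delta\sum_i\log x_i+f(x)
\]
on $Z$, where $f$ is an invariant polynomial. By Lemma~\ref{lem:morse}, we can choose $f$ so that all zeros of $d\Phi$ are nondegenerate and $|\partial f/\partial x_i|\le\delta$ on the closed unit polydisc for all $i$. The real part
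\[
h=\operatorname{Re}\Bigl(\sum_ix_i+f\Bigr)+\delta\sum_iy_i
\]
is a single-valued invariant Morse function with finitely many critical points. The last term makes it proper and bounded below on $\Omega$, even if $\Pi$ is unbounded.

\begin{lemma}\label{lem:thimbles}
Let $\operatorname{Crit}$ be the set of critical points of $h$ in $\Omega$. There is a $\Gamma$-isomorphism $H^d(\Omega,E;\Z)\cong\Z[\operatorname{Crit}]\otimes\mathrm{or}$.
\end{lemma}
\begin{proof}
We first construct a vector field $\xi$ on a neighborhood of $\Omega$ in $Z$ such that
\begin{enumerate}
\item[(a)] $\xi h<0$ on $\Omega\setminus\operatorname{Crit}$;
\item[(b)] for each $i$, we have $\xi x_i=-1$ near $\Omega\cap\{|x_i|=1\}$.
\end{enumerate}
Let $q\in\Omega$ be a point for which $J=\{i:|q_i|=1\}$ is nonempty, and put $I=\{i:|q_i|\ge\delta\}\supseteq J$. By \eqref{eq:large} and the choice of $c$, there is a smooth function $m\colon Z\to M_\C$ with
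\[
m_i(x)=-1/x_i\quad(i\in J),\qquad m_i(x)=0\quad(i\in I\setminus J),\qquad |m_i(q)|\le c\quad(i\in[n]).
\]
Consider the vector field with $\xi x_i=m_ix_i$. At $q$, the terms $x_i$ of $\Phi$ with $i\in I$ contribute $-|J|$ to $\xi h$. The remaining terms $x_i$ contribute at most $nc\delta$ in total, and the same bound holds for the logarithmic terms and for $f$. Therefore
\[
\xi h(q)\le-1+3nc\delta=-\tfrac14 .
\]
In particular $q$ is not critical. We use this field on a neighborhood of $q$ on which $\xi h<0$ and $|x_i|<1$ for $i\notin J$. On $\Omega^\circ=\{x\in Z:|x_i|<1\text{ for all }i\}$ we use a negative gradient of $h$. A locally finite partition of unity gives a field satisfying (a) and (b).

As long as a forward trajectory of $\xi$ stays in $\Omega$, it stays in a compact set, since $h$ does not increase. Where $|x_i|=1$, condition (b) gives $|x_i(t)|^2=1-2t\operatorname{Re}x_i+t^2$ for small $t$. So trajectories starting in $E$ leave $\Omega$ immediately, while those starting in $\Omega\setminus E$ lie in $\Omega^\circ$ for small $t>0$.

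As in Wa\.zewski's theorem \cite[Chapter II]{Conley}, the first time $\tau(x)\in[0,\infty]$ at which the trajectory of $x\in\Omega$ meets $E$ is continuous in $x$. It is lower semicontinuous because $E$ is closed, and upper semicontinuous because the trajectory then leaves the closed set $\Omega$. Stopping the flow at time $\tau$ gives a continuous semiflow on $\Omega$ which fixes $E$.

Put $\Omega^b=E\cup\{x\in\Omega:h(x)\le b\}$. If $[b,b']$ misses $h(\operatorname{Crit})$, then $\xi h$ is bounded away from $0$ on the compact set $\Omega\cap h^{-1}[b,b']$. The semiflow preserves $\Omega^b$ and $\Omega^{b'}$, and it carries the second into the first in finite time. Hence $\Omega^b\hookrightarrow\Omega^{b'}$ is a homotopy equivalence.

This argument applies equally to any smooth function that agrees with $h$ outside a compact subset of $\Omega^\circ$. It is the only non-local ingredient in the proof of the cell attachment theorem \cite[Theorem 3.2]{Milnor}. We carry out that proof in equivariant Morse charts \cite[Lemma 4.1]{Wasserman} contained in $\Omega^\circ$. For a critical value $v$ and small $\epsilon>0$, it shows that $H_*(\Omega^{v+\epsilon},\Omega^{v-\epsilon})$ has a basis of oriented descending discs, one for each point of $\operatorname{Crit}$ at level $v$. The group $\Gamma$ permutes the discs.

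Let $N\subseteq T_xZ=M_\C$ be the tangent space of the disc at $x$. The Hessian of $h$ is the real part of a nondegenerate complex quadratic form, so it changes sign under multiplication by $\sqrt{-1}$. Thus $\dim N=d$ and $M_\C=N\oplus\sqrt{-1}N$. It follows that each element of $\Gamma_x$ has the same determinant on $N$ as on $M$.

Consequently $H_*(\Omega^{v+\epsilon},\Omega^{v-\epsilon})\otimes\mathrm{or}$ lies in degree $d$, and is the permutation lattice on the critical points at level $v$. Hence $H_*(\Omega,E)$ lies in degree $d$, and $H_d(\Omega,E)\otimes\mathrm{or}$ is an iterated extension of these lattices. The extensions split by the proof of Lemma~\ref{lem:perm}(1). Taking duals completes the proof.
\end{proof}

Lemmas~\ref{lem:cohomology} and~\ref{lem:thimbles} prove Proposition~\ref{prop:abelian}.

\subsection{Passing to a maximal torus}
We return to the notation of Section~\ref{sec:2} and put $C=\rho+\Lambda$. The Weyl character formula defines a $G$-equivariant map
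\[
\ind\colon\Z[C]\to R(H),\qquad
e^\mu\mapsto\frac{\sum_{w\in W}\sgn(w)e^{w\mu}}{\sum_{w\in W}\sgn(w)e^{w\rho}} .
\]
Each $\mu\in C$ either is fixed by a reflection, or has a free $W$-orbit containing a unique strictly dominant element. So $\ind$ identifies $\Alt(\Z[C])$ with $R(H)$.

For a cocharacter $\lambda$ of $T$, let $I(\lambda)=\{i:\langle\beta_i,\lambda\rangle<0\}$. The next lemma is a $K$-theoretic form of the presentation in~\cite{ES}. It needs no hypothesis on stabilizers and allows $\Vss=\emptyset$.

\begin{lemma}\label{lem:presentation}
Let $\mathcal I$ be the kernel of $R(H)\to K_0^H(\Vss)$, and put $\mathcal I_\lambda=\ind(\kappa_{I(\lambda)}\Z[C])$. If $V^{\lambda\ge0}\cap\Vss=\emptyset$, then $\mathcal I_\lambda\subseteq\mathcal I$. Moreover,
\[
\mathcal I=\sum_{\langle\theta,\lambda\rangle<0}\mathcal I_\lambda .
\]
\end{lemma}
\begin{proof}
Choose a Borel subgroup $B'$ with $T\subseteq B'\subseteq P(\lambda)$, and consider the proper map
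\[
\pi_\lambda\colon H\times_{B'}V^{\lambda\ge0}\hookrightarrow H/B'\times V\to V .
\]
The first two spaces have $K_0^H=\Z[\Lambda]$. By the Koszul resolution, pushforward along the embedding is multiplication by a unit times $\kappa_{I(\lambda)}$. By the Borel--Weil--Bott theorem, pushforward along the projection is $f\mapsto\pm\ind(e^{\rho'}f)$ for some $\rho'\in W\rho$. So the image of $\pi_{\lambda*}$ is $\mathcal I_\lambda$. Its elements are supported on $HV^{\lambda\ge0}$, which proves the first assertion and the inclusion $\supseteq$.

Conversely, suppose that a class in $R(H)$ vanishes on $U_{j-1}$. By localization, its restriction to $U_j$ comes from $K_0^H(\mathcal S_j)$. By (K2), $\pi_{\lambda_j}^{-1}(U_j)\to\mathcal S_j$ is a bundle with fiber $P(\lambda_j)/B'$. Pushforward along it is surjective by the projection formula, and every class on $\pi_{\lambda_j}^{-1}(U_j)$ extends to the whole source of $\pi_{\lambda_j}$. After subtracting an element of $\mathcal I_{\lambda_j}$, our class therefore vanishes on $U_j$. Induction on $j$ gives the inclusion $\subseteq$.
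\end{proof}

From now on we assume that all stabilizers on $\Vss$ are finite. We may also assume $H\ne1$ and $\Vss\ne\emptyset$. Then the $\beta_i$ span $\Lambda_\R$.

A \emph{flat} is a set $F\subseteq[n]$ containing every $i$ such that $\beta_i$ lies in the span of $\{\beta_j:j\in F\}$. Its rank $\rk F$ is the dimension of that span. Let $\mathcal F$ be the set of flats other than $[n]$. For $F\in\mathcal F$, let $T_F\ne1$ be the identity component of $\bigcap_{i\in F}\ker\beta_i$. Its centralizer $L_F$ in $H$ is connected reductive, and we let $W_F\subseteq W$ be the Weyl group of $L_F$.

\begin{lemma}\label{lem:levi}
For every $F\in\mathcal F$, the module
\[
K_F=\Z[C]\Big/\sum_{\langle\theta,\lambda\rangle<0}\kappa_{I(\lambda)\cap F}\,\Z[C]
\]
is $W_F$-negligible.
\end{lemma}
\begin{proof}
The representation $V^{T_F}$ of $L_F$ has weights $(\beta_i)_{i\in F}$. Its points have infinite stabilizers, so they are unstable for $H$. By (K1) they are unstable for $L_F$.

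Apply Lemma~\ref{lem:presentation} to this representation. With $\rho_F$ the half-sum of the positive roots of $L_F$, it shows that $\sum\kappa_{I(\lambda)\cap F}\Z[\rho_F+\Lambda]$ surjects onto $R(L_F)$. So the quotient of $\Z[\rho_F+\Lambda]$ by this submodule is $W_F$-negligible. Since $\rho-\rho_F$ is $W_F$-invariant, multiplication by $e^{\rho-\rho_F}$ identifies this quotient with $K_F$.
\end{proof}

\subsection{Truncating the polyhedron}
The vector $\theta$ need not be generic. For example, let $(g,t)\in\mathrm{GL}_2\times\C^\times$ act on $\C^2\oplus\C^2\oplus\C$ by $(gv,tgv',t^{-1}z)$, and let $\theta=\det g$. The action on $\Vss=\{z\det(v,v')\ne0\}$ is free, yet $\theta$ is a sum of two weights in a lattice of rank three.

We therefore modify the data. Fix a norm on $\Lambda_\R$, and let $\cone(J)$ be the cone spanned by $\{\beta_j:j\in J\}$. Choose a transcendental number $\varepsilon\in(0,\frac12)$ so small that the following hold for every $J\subseteq[n]$.
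\begin{enumerate}
\item[(E1)] If $\theta\notin\cone(J)$, then its distance from $\cone(J)$ exceeds $\varepsilon\max_i|\beta_i|$.
\item[(E2)] If $\theta$ is in the interior of $\cone(J)$, then $\theta=\sum_{j\in J}y_j\beta_j$ with all $y_j\ge\varepsilon$.
\end{enumerate}
Put $\varepsilon_F=\varepsilon^{1+\rk F}$. Let $\Lambda'=\Lambda\oplus\bigoplus_{F\in\mathcal F}\Z\eta_F$, with $\Gamma$ permuting the $\eta_F$, and let $C'=\rho+\Lambda'$. With the index set $[n]\sqcup\mathcal F$, define
\[
\beta_i'=\beta_i+\sum_{F\not\ni i}\eta_F,\qquad
\beta'_F=-\eta_F,\qquad
\theta'=\theta+\sum_F\varepsilon_F\eta_F .
\]
These are data as in Section~\ref{sec:abelian}. Write $y(F^c)=\sum_{i\notin F}y_i$. The new polyhedron is
\[
\Pi'=\{y\in\Pi:y(F^c)\ge\varepsilon_F\text{ for all }F\in\mathcal F\},
\]
its additional coordinates being $y_F=y(F^c)-\varepsilon_F$.

\begin{lemma}\label{lem:generic}
For every $y\in\Pi'$, the flats $F$ with $y_F=0$ form a chain. The vector $\theta'$ is generic.
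\end{lemma}
\begin{proof}
Suppose that $y_F=y_{F'}=0$ with $F$ and $F'$ incomparable. The flat $F\cap F'$ has rank $k$ less than both $\rk F$ and $\rk F'$. Then
\[
y\bigl((F\cap F')^c\bigr)\le\varepsilon_F+\varepsilon_{F'}\le2\varepsilon^{k+2}<\varepsilon_{F\cap F'},
\]
a contradiction.

Now let $\ell\colon\Lambda'\to\Z$ vanish on all the new weights whose coordinate at $y$ is positive. We must show that $\ell=0$. We have $\ell(\eta_F)=0$ unless $y_F=0$, and
\[
0=\ell(\theta')=\ell(\theta)+\sum_{y_F=0}\ell(\eta_F)\,\varepsilon^{1+\rk F}.
\]
The flats in this sum have distinct ranks and $\varepsilon$ is transcendental. So $\ell(\eta_F)=0$ for all $F$, and hence $\ell(\beta_i)=0$ whenever $y_i>0$. If $\ell\ne0$, then $F=\{i:\ell(\beta_i)=0\}$ belongs to $\mathcal F$ and has $y(F^c)=0$. This is impossible on $\Pi'$.
\end{proof}

\begin{lemma}\label{lem:comparison}
Let $K'=K(\beta',\theta',C')$. Then $\Alt(K')\cong K_0^H(\Vss)$ as $G$-modules.
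\end{lemma}
\begin{proof}
Put $z_F=1-e^{-\eta_F}$ and $z_D=\prod_{F\in D}z_F$ for $D\subseteq\mathcal F$. The relations of $K'$ are generated by the elements $z_D\prod_{i\in I}(1-e^{\beta_i'})$ with $\Pi'_{I\sqcup D}=\emptyset$. Let $Q_D$ be the quotient of $\Z[C']$ by the multiples of
\[
z_F\quad(F\notin D)\qquad\text{and}\qquad\prod_{i\in I}(1-e^{\beta'_i})\quad(\Pi'_{I\sqcup D}=\emptyset).
\]
The submodules $K'_k=\sum_{|D|=k}z_DK'$ form a finite decreasing filtration of $K'$. Multiplication by the elements $z_D$ gives $\Gamma$-equivariant surjections
\begin{equation}\label{eq:graded}
\bigoplus_{|D|=k}Q_D\twoheadrightarrow K'_k/K'_{k+1},
\end{equation}
and $K'/K'_1=Q_\emptyset$.

\emph{Step 1: $K_1'$ is $W$-negligible.}
Let $D\ne\emptyset$. If $D$ is not a chain, then $Q_D=0$ by Lemma~\ref{lem:generic}. Otherwise let $F$ be its smallest element. For $F'\in D$, the group $W_F$ centralizes $T_{F'}\subseteq T_F$, so it fixes $\eta_{F'}$. An index $i\in F$ belongs to every member of $D$, so $e^{\beta_i'}$ acts on $Q_D$ as $e^{\beta_i}$.

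Suppose that $\langle\theta,\lambda\rangle<0$, and let $I=I(\lambda)\cap F$. Then $\theta\notin\cone(F\setminus I)$. A point $y\in\Pi'_{I\sqcup D}$ would have $y(F^c)\le\varepsilon$, and so would put $\theta$ within distance $\varepsilon\max|\beta_i|$ of this cone. By (E1), $\Pi'_{I\sqcup D}=\emptyset$. Hence $Q_D$ is a quotient of the $W_F$-module
\[
K_F\otimes\Z[e^{\pm\eta_{F'}}:F'\in D],
\]
where the action on the second factor is trivial.

By Lemma~\ref{lem:levi}, $\sum_{w\in W_F}\sgn(w)w$ annihilates $Q_D\otimes\Q$. The element $\sum_{w\in W}\sgn(w)w$ is a left multiple of it. So the source of \eqref{eq:graded} is $W$-negligible for all $k\ge1$, and hence so is $K_1'$. Lemma~\ref{lem:alt} gives $\Alt(K')=\Alt(Q_\emptyset)$.

\emph{Step 2: $\Alt(Q_\emptyset)=K_0^H(\Vss)$.}
We have $Q_\emptyset=\Z[C]/\mathcal J$ with $\mathcal J=\sum_{\Pi'_I=\emptyset}\kappa_I\Z[C]$, where $I$ runs over subsets of $[n]$. We claim that $\ind(\mathcal J)=\mathcal I$.

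If $\langle\theta,\lambda\rangle<0$, then $\Pi'_{I(\lambda)}\subseteq\Pi_{I(\lambda)}=\emptyset$. So $\mathcal I\subseteq\ind(\mathcal J)$ by Lemma~\ref{lem:presentation}.

Conversely, suppose that $\Pi'_I=\emptyset$, and put $J=[n]\setminus I$. If $\theta$ were interior to $\cone(J)$, then $J$ would lie in no $F\in\mathcal F$, and (E2) would give a point of $\Pi'_I$. So there is a cocharacter $\lambda\ne0$ which is nonnegative on the rational cone $\cone(J)$ and has $\langle\theta,\lambda\rangle\le0$. In particular $I(\lambda)\subseteq I$.

Suppose that $v\in V^{\lambda\ge0}$ is semistable. Then $\langle\theta,\lambda\rangle=0$, so semi-invariants are constant along $\lambda(t)v$. Thus $\lim_{t\to0}\lambda(t)v$ is a semistable point fixed by $\lambda$, contrary to our hypothesis. Hence $V^{\lambda\ge0}\cap\Vss=\emptyset$, and Lemma~\ref{lem:presentation} gives $\ind(\kappa_I\Z[C])\subseteq\mathcal I_\lambda\subseteq\mathcal I$. This proves the claim.

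Since $\Alt(\Z[C])=R(H)$, it follows that $\Alt(Q_\emptyset)$ is $R(H)/\mathcal I$ modulo torsion. By Lemma~\ref{lem:summand}, this is $K_0^H(\Vss)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:generic} and Proposition~\ref{prop:abelian}, $K'$ is a permutation lattice for $\Gamma$. By Lemmas~\ref{lem:alt} and~\ref{lem:comparison}, $K_0^H(\Vss)$ is a monomial lattice for $G$. By Lemma~\ref{lem:summand} it is a direct summand of $R(H)$, whose basis of irreducible representations is permuted by $G$. Lemma~\ref{lem:perm}(2) now shows that it is a permutation lattice. The statement about cohomology follows from Lemma~\ref{lem:chern}, since the Chern character is equivariant.
\end{proof}

\begin{remark}
The proof identifies $S$. It is the set of those $W$-orbits in $\operatorname{Crit}$, formed for the data $(\beta',\theta',C')$, whose stabilizers in $W$ lie in $\ker(\sgn)$.
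\end{remark}

\section{Proof of Theorem \ref{thm:spherical}}\label{sec:4}

A spherical variety is rational, so $\mathcal A=G\cdot\operatorname{Aut}^0(X)$ is a linear algebraic group. A connected linear group acts trivially on $K_0$ of a smooth variety, by homotopy invariance, because it is generated by copies of $\mathbb G_a$ and $\mathbb G_m$. It therefore suffices to treat the action of $\pi_0(\mathcal A)$.

Consider the image in $\mathcal A$ of a connected reductive group under which $X$ is spherical. By Mostow's theorem~\cite{Mostow}, it lies in a reductive complement $L$ to the unipotent radical of $\mathcal A$. Choose a maximal torus and a Borel subgroup $T\subseteq B\subseteq L^0$. Then $B$ has a dense orbit on $X$, and hence finitely many orbits~\cite{Brion,Vinberg}. Let $N$ be the normalizer of the pair $(B,T)$ in $L$, so that $N/T=\pi_0(\mathcal A)$. The group $N$ centralizes the sum $\lambda$ of the positive coroots of $L^0$.

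\begin{lemma}\label{lem:fixed}
The components of $X^\lambda$ are smooth projective toric varieties. If $Y$ is an $N$-stable union of components, then $K_0(Y)$ is a permutation lattice for $N/T$.
\end{lemma}
\begin{proof}
The fixed locus is smooth and projective. Suppose that $x$ and $bx$ both lie in $X^\lambda$, where $b\in B$ has torus part $b_0\in T$. Then
\[
bx=\lim_{t\to0}\lambda(t)b\lambda(t)^{-1}x=b_0x .
\]
So $T$ has finitely many orbits on $X^\lambda$, and each component is toric for a quotient of $T$.

An element of $N$ preserving a component normalizes its torus. It is therefore a fan automorphism followed by a translation, and translations act trivially on $K_0$. By Theorem~\ref{thm:main} for the Cox construction, $K_0$ of a component is a permutation lattice for its stabilizer. Induction to $N/T$ completes the proof.
\end{proof}

Embed $X$ in $\PP(U)$ by the complete linear system of a very ample line bundle with $N$-invariant class. Lift $\lambda$ to $U$, with weight spaces $U_k$. An element of $N$ commutes with $\lambda$ on $\PP(U)$, so it shifts all weights by one constant. This constant is zero, as $U$ is finite-dimensional. Hence the closed sets
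\[
X_k=X\cap\PP\Bigl(\bigoplus_{l\ge k}U_l\Bigr),\qquad Y_k=X\cap\PP(U_k)
\]
are $N$-stable, and $X^\lambda=\bigsqcup_kY_k$.

By the theorem of Bia\l ynicki-Birula~\cite{BB}, the limit map $X_k\setminus X_{k+1}\to Y_k$ is a bundle of affine spaces over each component. Filter $K_0(X)$ by the subgroups generated by sheaves supported on $X_k$. Localization and homotopy invariance give $N$-equivariant surjections
\begin{equation}\label{eq:BB}
K_0(Y_k)\twoheadrightarrow\operatorname{gr}_kK_0(X).
\end{equation}

The Chow motive of $X$ is the direct sum of Tate twists of the motives of the components of $X^\lambda$ \cite[Section 3]{Brosnan}. So $\rk K_0(X)=\sum_k\rk K_0(Y_k)$. As the groups $K_0(Y_k)$ are free of finite rank, all the maps \eqref{eq:BB} are bijective. By Lemmas~\ref{lem:fixed} and~\ref{lem:perm}(1), $K_0(X)$ is a permutation lattice.

The same motivic decomposition and Lemma~\ref{lem:chern} show that $K_0(X)\otimes\Q\to H^*(X;\Q)$ is bijective. This proves Theorem~\ref{thm:spherical}. \qed

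\section{Euler characteristics and limits of the results}\label{sec:5}

Let $X$ be a smooth projective variety as in Theorem~\ref{thm:main} or Theorem~\ref{thm:spherical}. Its odd cohomology vanishes. As in \cite[Section 4]{GQSX}, the Lefschetz formula for maps of finite order gives
\begin{equation}\label{eq:euler}
\operatorname{Tr}\bigl(g\mid H^*(X)\bigr)=\chi(X^g)=|S^g|\qquad(g\in G).
\end{equation}
In particular, $0\le\chi(X^g)\le\chi(X^{g^k})$ for all $k$.

\begin{remark}
Theorem~\ref{thm:spherical} does not extend to rational varieties of complexity one. Let $F$ be a squarefree binary sextic, and let $X$ be the conic bundle $uv=F(s,t)w^2$ over $\PP^1$. It is a smooth projective rational surface, and $\C^\times$ acts on it by scaling $u$ and $v$ inversely. The fixed locus of the involution $u\leftrightarrow v$ is a curve of genus two. So the involution has trace $-2$ on $H^*(X)$, and \eqref{eq:euler} cannot hold.
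\end{remark}

\begin{remark}
In the integral statements, $K_0(X)$ cannot be replaced by $H^*(X;\Z)$. Let $\Sigma$ be the fan of a smooth projective model of the norm-one torus of a biquadratic extension, with $G=(\Z/2)^2$. Then $H^1(G,\operatorname{Pic}X_\Sigma)=\Z/2$ by~\cite{CTS}. So $H^2(X_\Sigma;\Z)$ is not a direct summand of a permutation lattice.
\end{remark}

\begin{remark}
When stabilizers are nontrivial, Theorem~\ref{thm:main} concerns the stack. It makes no claim about the cohomology of the coarse space, which is the subject of Stanley's question for singular fans. We also do not construct exceptional collections. Finally, a common generalization of our two theorems would treat GIT quotients of smooth spherical varieties by connected reductive subgroups. We have not been able to prove this, since the potential of Section~\ref{sec:abelian} uses the linear structure of $V$.
\end{remark}

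\begin{thebibliography}{99}

\bibitem{BB} A. Bia\l ynicki-Birula, \emph{Some theorems on actions of algebraic groups}, Ann. of Math. 98 (1973), 480--497.

\bibitem{Brion} M. Brion, \emph{Quelques propri\'et\'es des espaces homog\`enes sph\'eriques}, Manuscripta Math. 55 (1986), 191--198.

\bibitem{Brosnan} P. Brosnan, \emph{On motivic decompositions arising from the method of Bia\l ynicki-Birula}, Invent. Math. 161 (2005), 91--111.

\bibitem{CT} A.-M. Castravet and J. Tevelev, \emph{Derived category of moduli of pointed curves II}, arXiv:2002.02889.

\bibitem{CTS} J.-L. Colliot-Th\'el\`ene and J.-J. Sansuc, \emph{La $R$-\'equivalence sur les tores}, Ann. Sci. \'Ecole Norm. Sup. 10 (1977), 175--229.

\bibitem{Conley} C. Conley, \emph{Isolated invariant sets and the Morse index}, CBMS Regional Conference Series 38, AMS, 1978.

\bibitem{CLS} D. Cox, J. Little and H. Schenck, \emph{Toric varieties}, Graduate Studies in Mathematics 124, AMS, 2011.

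\bibitem{ES} G. Ellingsrud and S. A. Str\o mme, \emph{On the Chow ring of a geometric quotient}, Ann. of Math. 130 (1989), 159--187.

\bibitem{EHLZ} D. Erman, A. Hanlon, G. Liu and H. Zheng, \emph{The geometric Merkurjev--Panin conjecture for the Cox category}, arXiv:2512.19112.

\bibitem{GQSX} T. Gui, C. Qin, K. Shen and R. Xiong, \emph{Permutation representations on cohomology of toric varieties}, arXiv:2609.06597.

\bibitem{HL} D. Halpern-Leistner, \emph{The derived category of a GIT quotient}, J. Amer. Math. Soc. 28 (2015), 871--912.

\bibitem{HaLa} M. Harada and G. D. Landweber, \emph{The $K$-theory of abelian versus nonabelian symplectic quotients}, arXiv:math/0601294.

\bibitem{Hoskins} V. Hoskins, \emph{Stratifications associated to reductive group actions on affine spaces}, Q. J. Math. 65 (2014), 1011--1047.

\bibitem{Iritani} H. Iritani, \emph{An integral structure in quantum cohomology and mirror symmetry for toric orbifolds}, Adv. Math. 222 (2009), 1016--1079.

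\bibitem{King} A. D. King, \emph{Moduli of representations of finite-dimensional algebras}, Quart. J. Math. Oxford 45 (1994), 515--530.

\bibitem{Kirwan84} F. Kirwan, \emph{Cohomology of quotients in symplectic and algebraic geometry}, Princeton University Press, 1984.

\bibitem{Kirwan85} F. Kirwan, \emph{Partial desingularisations of quotients of nonsingular varieties and their Betti numbers}, Ann. of Math. 122 (1985), 41--85.

\bibitem{MP} A. S. Merkurjev and I. A. Panin, \emph{$K$-theory of algebraic tori and toric varieties}, $K$-Theory 12 (1997), 101--143.

\bibitem{Milnor} J. Milnor, \emph{Morse theory}, Princeton University Press, 1963.

\bibitem{Mostow} G. D. Mostow, \emph{Fully reducible subgroups of algebraic groups}, Amer. J. Math. 78 (1956), 200--221.

\bibitem{Roberts} M. Roberts, \emph{Equivariant Milnor numbers and invariant Morse approximations}, J. London Math. Soc. 31 (1985), 487--500.

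\bibitem{Stembridge} J. R. Stembridge, \emph{Some permutation representations of Weyl groups associated with the cohomology of toric varieties}, Adv. Math. 106 (1994), 244--301.

\bibitem{Vinberg} \`E. B. Vinberg, \emph{Complexity of actions of reductive groups}, Funct. Anal. Appl. 20 (1986), 1--11.

\bibitem{Wasserman} A. G. Wasserman, \emph{Equivariant differential topology}, Topology 8 (1969), 127--150.

\bibitem{Wuebben} B. J. Wuebben, \emph{Fan symmetries and exceptional collections on toric Fano varieties}, arXiv:2612.13018.

\bibitem{Xie} F. Xie, \emph{Toric surfaces over an arbitrary field}, arXiv:1610.06612.

\end{thebibliography}

\end{document}
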